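\documentclass[a4paper,leqno,10pt]{article}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\bA}{\mathbf A}
\newcommand{\G}{\mathsf G}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\restr}{\mathbin{\llcorner}}
\newcommand{\Kiso}{\mathsf K_{d,N}}
\DeclareMathOperator{\Der}{D}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\trace}{trace}

\title{The isoperimetric inequality for varifolds in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
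We show that a rectifiable $d$-varifold in $\R^N$ with finite mass $M$ and density at least one satisfies
$\|\delta V\|(\R^N)^d\ge(\sqrt\pi/e)\,d^d\omega_dM^{d-1}$.
This is the Euclidean isoperimetric inequality up to the factor $\sqrt\pi/e>0.65$, in every dimension and codimension. In codimension at most four we obtain the optimal constant for every varifold of finite mass, with the $L^{d/(d-1)}$ norm of the density on the right. Neither second-order rectifiability nor a lower density bound is needed for this. The first result rests on an entropy estimate, the second on the convexity of the fibers of a gradient map.
\end{abstract}

\section{Introduction}

We prove that the Euclidean isoperimetric inequality holds for varifolds of any dimension and codimension, up to a universal factor. Let $V=\mathbf v(S,\theta)$ be a rectifiable $d$-varifold in $\R^N$, $2\le d<N$, with finite mass $M$ and $\theta\ge\theta_0>0$. Then
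\begin{equation}\label{eq:intro-1}
 \|\delta V\|(\R^N)^d\ \ge\ \frac{\sqrt\pi}{e}\;d^d\omega_d\,\theta_0\,M^{d-1};
\end{equation}
see Theorem~\ref{thm:universal}. Flat balls show that the factor $\sqrt\pi/e=0.652\ldots$ cannot be replaced by a number larger than one. Thus the best constant in $\|\delta V\|(\R^N)\ge C\theta_0^{1/d}M^{(d-1)/d}$ lies between $(1-0.43/d)\,d\omega_d^{1/d}$ and $d\omega_d^{1/d}$, whatever the codimension.

Our second result concerns an arbitrary $d$-varifold $V$ of finite mass and finite total first variation. If $\mathbf v(S,\theta)$ is its rectifiable part, then
\begin{equation}\label{eq:intro-2}
 \|\delta V\|(\R^N)\ \ge\ \Kiso\Bigl(\int_S\theta^{d/(d-1)}\dd\cH^d\Bigr)^{(d-1)/d},
\end{equation}
with $\Kiso$ as in \eqref{eq:K}; see Theorem~\ref{thm:sobolev}. For $N-d\le4$ this is the optimal constant $d\omega_d^{1/d}$. For larger $N$ it stays above a positive number depending only on $d$. We do not determine the optimal constant in codimension five or more.

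The first inequalities of this kind are due to Allard~\cite{Allard} and Michael--Simon~\cite{MS}. The Euclidean constant was obtained by Almgren~\cite{Almgren} for minimizing currents, by Brendle~\cite{Brendle} for smooth submanifolds of codimension at most two (see also \cite{BE}), and by Han--Xu~\cite{HX} for smooth submanifolds of codimension at most four. Santilli~\cite{Santilli} proved the inequality with Brendle's constant for rectifiable varifolds that have a positive lower density bound and are carried by countably many $C^2$ submanifolds. Tsiamis~\cite{Tsiamis} and, under further hypotheses, Gaudet~\cite{Gaudet} treated integral varifolds. These results for varifolds are sharp in codimension at most two. Inequality \eqref{eq:intro-2} implies the main theorem of \cite{Santilli} without its two hypotheses, and has a strictly larger constant whenever $N-d\ge3$; see Corollary~\ref{cor:sharp}.

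In the normalization of \eqref{eq:intro-1}, Brendle's constant gives a factor that tends to zero as $N\to\infty$, and also as $d\to\infty$ in each fixed codimension $N-d\ge3$. For a refinement in these codimensions see Sun~\cite{Sun}. Sharp inequalities in arbitrary codimension are known for the logarithmic Sobolev inequality~\cite{BrendleLog}, for the $L^2$ Michael--Simon inequality~\cite{CM}, and for Sobolev exponents at least two on minimal submanifolds~\cite{XZ}. They do not include the isoperimetric case. We know of no earlier bound of the form \eqref{eq:intro-1} with a factor independent of $d$ and $N$, even for smooth minimal submanifolds. For minimal surfaces, \eqref{eq:intro-2} also improves the factor $1/\sqrt2$ of Stone~\cite{Stone} to $441/512$; see Corollary~\ref{cor:integral}.

To prove \eqref{eq:intro-1} we solve a problem of Cheeger type on $V$, after which the first variation behaves much like a bounded mean curvature. We then follow the entropy of the Gaussian regularizations of the weight measure. This is in the spirit of Stam~\cite{Stam}, and uses a pointwise form of the derivative formula of Guo--Shamai--Verd\'u~\cite{GSV}. Fisher information also appears in \cite{DGPR}, in the proof of a non-sharp anisotropic inequality.

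To prove \eqref{eq:intro-2} we solve the Neumann problem of Cabr\'e~\cite{Cabre} and Brendle~\cite{Brendle} for a mollification of $V$, and pass to the limit in the Legendre transforms. The idea of reaching codimension four by a radial estimate on the contact fibers is due to Han--Xu~\cite{HX}. We give an elementary estimate of this type and apply it to a nonsmooth convex function. For $N-d\ge5$ we also average over linear images, as Castillon~\cite{Castillon} did with orthogonal projections. For this purpose we work with positive matrix fields of bounded divergence, as in Serre~\cite{Serre}.

\subsection*{Notation}

Throughout, $2\le d<N$, $q=N-d$ and $p=d/(d-1)$. Open balls are denoted by $B_r(x)$, and $\BB=B_1(0)\subset\R^N$. The unit ball of $\R^k$ has volume $\omega_k$, with $\omega_0=1$; recall that $k\omega_k=2\pi\omega_{k-2}$. For matrices, $A\bullet B=\trace(A^TB)$ and $|A|^2=A\bullet A$. If $A\ge0$ has eigenvalues $\lambda_1(A)\ge\lambda_2(A)\ge\cdots$, we put
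\[
 \G(A)=\bigl(\lambda_1(A)\cdots\lambda_d(A)\bigr)^{1/d}.
\]
The function $\G$ is continuous, positively $1$-homogeneous and nondecreasing. For a rectifiable varifold $V=\mathbf v(S,\theta)$ we take $S$ Borel and $\theta>0$ on $S$. We let $\Pi_x$ be the projection onto its tangent plane at $x$, and $\nabla^V=\Pi\nabla$.

\section{Convex potentials}\label{sec:convex}

In this section and the next, $q\ge4$.

\subsection{Convex sets and concentric spheres}

\begin{lemma}\label{lem:spheres}
If $Y\subset\R^q$ is nonempty, closed and convex, then
$R\mapsto R^{-1}\cH^{q-1}(\partial B_R(0)\setminus Y)$ is nondecreasing on $(0,\infty)$.
\end{lemma}
\begin{proof}
Let $a$ be the point of $Y$ nearest to the origin. For $R\le|a|$ the function equals $q\omega_qR^{q-2}$. If $a\ne0$, it is continuous at $R=|a|$, because $Y\subset\{y:y\cdot a\ge|a|^2\}$. For $R>|a|$ parametrize $\partial B_R(0)$ by $a+\ell v$, where $|v|=1$ and
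\[
 \ell=t-a\cdot v,\qquad t=\bigl(R^2-|a|^2+(a\cdot v)^2\bigr)^{1/2}>|a\cdot v|.
\]
The angle between $v$ and the normal of the sphere has cosine $t/R$. Hence
\[
 R^{-1}\cH^{q-1}(\partial B_R(0)\setminus Y)
 =\int_{|v|=1}1_{\{a+\ell v\notin Y\}}\,\frac{\ell^{q-1}}{t}\dd\cH^{q-1}(v).
\]
Fix $v$. Both $t$ and $\ell$ increase with $R$. The indicator is nondecreasing, since $Y$ is convex and contains $a$. The derivative of $\ell^{q-1}/t$ with respect to $t$ has the sign of $(q-2)t+a\cdot v$, which is positive.
\end{proof}

For $0<\tau<1/2$ define a signed weight on $\R^N$ by
\[
 \zeta_\tau(\xi)=\tau^{-2}\bigl(1_{\{1-\tau<|\xi|^2<1\}}-1_{\{1-2\tau<|\xi|^2<1-\tau\}}\bigr).
\]

\begin{lemma}[Radial estimate, cf.\ \cite{HX}]\label{lem:radial}
Every convex set $Y\subset\R^N$ of dimension at most $q$ satisfies
$\int_Y\zeta_\tau\dd\cH^q\le\pi^2\omega_{q-4}$. Moreover,
$\int\zeta_\tau\dd\cL^N\to\pi^2\omega_{N-4}$ as $\tau\downarrow0$.
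\end{lemma}
\begin{proof}
We may assume that $Y$ is closed and spans an affine $q$-plane $P$, at distance $h<1$ from the origin. The image of $\cH^q\restr Y$ under $\xi\mapsto|\xi|^2$ has density
\[
 m_Y(s)=\frac{\cH^{q-1}(Y\cap\{|\xi|^2=s\})}{2\sqrt{s-h^2}}\quad(s>h^2),\qquad m_Y(s)=0\quad(s\le h^2).
\]
In particular $m_P(s)=\frac12q\omega_q(s-h^2)_+^{q/2-1}$. Since $q\ge4$, the Lipschitz constant of $m_P$ on $[0,1]$ is at most $\frac14q(q-2)\omega_q=\pi^2\omega_{q-4}$. By Lemma~\ref{lem:spheres}, $m_P-m_Y$ is nondecreasing. Therefore
\[
 \int_Y\zeta_\tau\dd\cH^q
 =\int_{1-\tau}^1\frac{m_Y(s)-m_Y(s-\tau)}{\tau^2}\dd s
 \le\int_{1-\tau}^1\frac{m_P(s)-m_P(s-\tau)}{\tau^2}\dd s\le\pi^2\omega_{q-4}.
\]
For $\cL^N$ the corresponding density is $\frac12N\omega_Ns^{N/2-1}$, whose derivative at $s=1$ is $\pi^2\omega_{N-4}$.
\end{proof}

\subsection{The image of the gradient}

Let $\psi:\BB\to\R$ be convex, and let $D_\psi$ be the set of points at which $\psi$ has a second-order Taylor expansion. By Alexandrov's theorem $D_\psi$ has full measure. At each of its points $\nabla\psi$ is differentiable relative to its domain, with differential $\Der^2\psi$; see \cite[Theorem 14.25]{Villani}.

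\begin{theorem}\label{thm:image}
Let $E\subset\R^N$ be compact and countably $\cH^d$-rectifiable, with $\cH^d(E)<\infty$. Let $f:\R^N\to[0,\infty)$ be Borel and vanish outside $E$. Suppose that a convex function $\psi:\BB\to\R$ satisfies
\begin{equation}\label{eq:jacobian}
 f(\nabla\psi(\xi))\,\G(\Der^2\psi(\xi))\ge1\qquad(\xi\in D_\psi).
\end{equation}
Then $\int_Ef^d\dd\cH^d\ge\omega_{N-4}/\omega_{q-4}$.
\end{theorem}
\begin{proof}
On $D_\psi$ put $Q=\Der^2\psi$ and $J=\G(Q)^d$. By \eqref{eq:jacobian}, $\nabla\psi(D_\psi)\subset E$ and $Q$ has rank at least $d$. For $x\in E$ set
\[
 F_x=\{\xi\in D_\psi:\nabla\psi(\xi)=x\},\qquad Y_x=\{\xi\in\BB:x\in\partial\psi(\xi)\}.
\]
When $F_x\ne\varnothing$, let $\psi_x\ge0$ be $\psi$ minus its supporting affine function of slope $x$. Then $Y_x=\{\psi_x=0\}$ is convex and contains $F_x$. For $\xi\in F_x$ the kernel of $Q(\xi)$ contains $Y_x-\xi$, so $\dim Y_x\le q$.

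\medskip\noindent\emph{Step 1: the coarea formula.}
Let $Z_k$ consist of the points $\xi$ with $|\xi|\le1-2/k$ at which $\psi$ is differentiable and
\[
 \psi(\xi+v)\le\psi(\xi)+\nabla\psi(\xi)\cdot v+k|v|^2\qquad(|v|\le1/k).
\]
These sets are compact and increasing, and their union $Z$ contains $D_\psi$. Let $\xi,\xi'\in Z_k$ and $|v|=|\xi-\xi'|\le1/(2k)$. Convexity gives
\[
 (\nabla\psi(\xi')-\nabla\psi(\xi))\cdot v
 \le\psi(\xi'+v)-\psi(\xi)-\nabla\psi(\xi)\cdot(\xi'+v-\xi)\le4k|v|^2.
\]
Thus $\nabla\psi|_{Z_k}$ is Lipschitz. The coarea formula for Lipschitz maps between rectifiable sets \cite[3.2.22]{Federer}, applied to $\nabla\psi:D_\psi\cap Z_k\to E$, yields as $k\to\infty$
\begin{equation}\label{eq:coarea}
 \int\zeta_\tau\dd\cL^N=\int_E\int_{F_x}\frac{\zeta_\tau}{J}\dd\cH^q\dd\cH^d(x).
\end{equation}
Only points $x$ with $F_x\ne\varnothing$ and $\dim Y_x=q$ contribute. We consider only such points from now on.

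\medskip\noindent\emph{Step 2: almost every fiber is convex up to a null set.}
Fix $\xi\in F_x$. A point $\xi'$ in the relative interior of $Y_x$ can be written as $t\xi+(1-t)\xi_0$, with $\xi_0\in Y_x$ and $0<t\le1$. Then
\[
 0\le\psi_x(\xi'+v)\le t\,\psi_x(\xi+v/t)=O(|v|^2),
\]
so $\xi'\in Z$ and $\nabla\psi(\xi')=x$. Each set $Z_k\setminus D_\psi$ is $\cL^N$-null. By Eilenberg's inequality \cite[2.10.25]{Federer}, it meets $\cH^d$-almost every fiber of $\nabla\psi|_{Z_k}$ in an $\cH^q$-null set. Consequently $\cH^q(Y_x\setminus F_x)=0$ for $\cH^d$-almost every $x$ under consideration.

\medskip\noindent\emph{Step 3: the Jacobian along a fiber.}
Let $T$ be the $d$-dimensional subspace orthogonal to $Y_x$. For $\xi\in F_x$, the matrix $Q(\xi)$ vanishes on $T^\perp$ and is positive definite on $T$. The ellipsoid $\cE(\xi)=\{v\in T:Q(\xi)v\cdot v\le1\}$ has volume $\omega_dJ(\xi)^{-1/2}$. Suppose that $\xi=\sum t_i\xi_i$ is a convex combination, with $\xi,\xi_i\in F_x$. Expanding
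\[
 \psi_x\Bigl(\xi+\varepsilon\sum t_iv_i\Bigr)\le\sum t_i\,\psi_x(\xi_i+\varepsilon v_i)
\]
to second order in $\varepsilon$ shows that $\sum t_i\cE(\xi_i)\subset\cE(\xi)$. The Brunn--Minkowski inequality then gives $1/J(\xi)\ge\min_i1/J(\xi_i)$.

It follows that $\{\xi\in F_x:1/J(\xi)>t\}$ is the intersection of $F_x$ with its own convex hull $Y_{x,t}\subset Y_x$. By \eqref{eq:jacobian} this set is empty for $t\ge f(x)^d$. Step~2 and Lemma~\ref{lem:radial} now give, for almost every $x$,
\[
 \int_{F_x}\frac{\zeta_\tau}{J}\dd\cH^q
 =\int_0^{f(x)^d}\int_{Y_{x,t}}\zeta_\tau\dd\cH^q\dd t\le\pi^2\omega_{q-4}\,f(x)^d.
\]
Insert this in \eqref{eq:coarea} and let $\tau\downarrow0$.
\end{proof}

\section{Matrix-valued measures of bounded divergence}\label{sec:matrix}

Let $\bA=A\mu$ be a finite, compactly supported measure on $\R^N$ with values in the positive semidefinite symmetric matrices. Here $\mu$ is a positive measure; by homogeneity, $\G(A)\mu$ depends only on $\bA$. Assume that
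\[
 \|\Div\bA\|:=\sup\Bigl\{\int A\bullet\Der X\dd\mu:X\in C_c^1(\R^N;\R^N),\ |X|\le1\Bigr\}<\infty.
\]

\begin{lemma}[Existence of a potential]\label{lem:potential}
Let $f:\R^N\to[0,\infty)$ be bounded and upper semicontinuous, and suppose that $d\int f\,\G(A)\dd\mu>\|\Div\bA\|$. Then some convex function $\psi:\BB\to\R$ satisfies \eqref{eq:jacobian}.
\end{lemma}
\begin{proof}
\emph{Step 1: a Neumann problem.}
Fix an open ball $\Omega\supset\spt\bA$ and bounded smooth functions $f_k\downarrow f$. The mollifications of $\bA$ converge weakly to $\bA$, and so do their total masses. By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}, the integral of $f_k\G$ along them converges to $\int f_k\G(A)\dd\mu$. Mollification does not increase $\|\Div\bA\|$.

Adding a small multiple $\varepsilon_kI$ to a sufficiently fine mollification, we obtain a smooth positive definite field $A_k$, equal to $\varepsilon_kI$ near $\partial\Omega$, and a number $c_k\in(0,1)$ such that
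\[
 c_kd\int_\Omega f_k\,\G(A_k)\dd\cL^N=\int_\Omega|\Div A_k|\dd\cL^N+\varepsilon_k\cH^{N-1}(\partial\Omega).
\]
This is the compatibility condition for
\[
 \Div(A_k\nabla u_k)=c_kd\,f_k\,\G(A_k)-|\Div A_k|\ \text{ in }\Omega,\qquad
 \partial_\nu u_k=1\ \text{ on }\partial\Omega,
\]
where $\nu$ is the outer normal. The right side is Lipschitz, so there is a solution $u_k\in C^2(\overline\Omega)$. Define
\[
 \psi_k(\xi)=\max_{x\in\overline\Omega}\{x\cdot\xi-u_k(x)\}\qquad(\xi\in\BB).
\]
Since $|\xi|<1$, the boundary condition forces every maximizer $x$ to lie in $\Omega$. There $\nabla u_k(x)=\xi$, and the equation gives
\begin{equation}\label{eq:contact}
 A_k(x)\bullet\Der^2u_k(x)\le d\,f_k(x)\,\G(A_k(x)).
\end{equation}
The functions $\psi_k$ are convex and uniformly Lipschitz. After adding constants to the $u_k$ and passing to a subsequence, they converge uniformly to a convex function $\psi$.

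\medskip\noindent\emph{Step 2: passage to the limit.}
Let $\xi\in D_\psi$, $x=\nabla\psi(\xi)$, $\varepsilon>0$ and $Q=\Der^2\psi(\xi)+\varepsilon I$. Let $\phi$ be a quadratic polynomial with gradient $x$ at $\xi$ and Hessian $Q$. Then $\psi-\phi$ has a strict local maximum at $\xi$, so $\psi_k-\phi$ has a local maximum at points $\xi_k\to\xi$.

Let $x_k$ be a maximizer in the definition of $\psi_k(\xi_k)$. It belongs to $\partial\psi_k(\xi_k)$, whence $x_k=\nabla\phi(\xi_k)\to x$. For small $v$,
\[
 u_k(x_k+Qv)\ge(x_k+Qv)\cdot(\xi_k+v)-\psi_k(\xi_k+v)
 \ge u_k(x_k)+\xi_k\cdot Qv+\tfrac12Qv\cdot v.
\]
Hence $\Der^2u_k(x_k)\ge Q^{-1}$. The trace of a product of symmetric matrices is at least the sum of the products of their oppositely ordered eigenvalues. Together with \eqref{eq:contact} and the arithmetic--geometric mean inequality, this gives at $x_k$
\[
 d\,f_k\,\G(A_k)\ge A_k\bullet Q^{-1}\ge\sum_{i=1}^d\frac{\lambda_i(A_k)}{\lambda_i(Q)}\ge d\,\frac{\G(A_k)}{\G(Q)}.
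\]
Since $\limsup_kf_k(x_k)\le f(x)$, we obtain $f(x)\G(Q)\ge1$. Let $\varepsilon\downarrow0$.
\end{proof}

\begin{theorem}\label{thm:matrix}
Let $S\subset\R^N$ be Borel and countably $\cH^d$-rectifiable. Let $\Xi\ge0$ be a Borel matrix field with $\bA\ge\Xi\,\cH^d\restr S$. Then
\[
 \|\Div\bA\|\ge d\Bigl(\frac{\omega_{N-4}}{\omega_{q-4}}\Bigr)^{1/d}\Bigl(\int_S\G(\Xi)^p\dd\cH^d\Bigr)^{1/p}.
\]
\end{theorem}
\begin{proof}
Let $f$ be a finite positive combination of indicators of compact subsets of $S$ of finite $\cH^d$ measure, and let $t>0$ satisfy $td\int_Sf\,\G(\Xi)\dd\cH^d>\|\Div\bA\|$. Since $\G$ is nondecreasing, Lemma~\ref{lem:potential} applies to $tf$. Theorem~\ref{thm:image} then gives $t^d\int f^d\dd\cH^d\ge\omega_{N-4}/\omega_{q-4}$. Taking the infimum over $t$, we find
\[
 d\Bigl(\frac{\omega_{N-4}}{\omega_{q-4}}\Bigr)^{1/d}\int_Sf\,\G(\Xi)\dd\cH^d
 \le\|\Div\bA\|\Bigl(\int_Sf^d\dd\cH^d\Bigr)^{1/d}.
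\]
The measure $\cH^d\restr S$ is $\sigma$-finite, so inner regularity and the duality of $L^d$ and $L^p$ conclude the proof.
\end{proof}

\section{The entropy of a Gaussian regularization}\label{sec:entropy}

From now on $q\ge1$ is arbitrary. Let $\mu$ be a compactly supported probability measure on $\R^N$, and let $\E$ denote expectation with respect to a standard Gaussian vector $g\in\R^N$. For $x\in\R^N$ and $s>0$ define
\begin{gather*}
 Z(x,s,g)=\int\exp\Bigl(\sqrt s\,g\cdot(y-x)-\frac s2|y-x|^2\Bigr)\dd\mu(y),\\
 U(x,s)=-\E\log Z(x,s,g),\qquad X_s=s^{-1}\nabla_xU(\cdot,s),\qquad \mathcal I(s)=\int U(x,s)\dd\mu(x).
\end{gather*}
The number $\mathcal I(s)$ is the mutual information of $x$ and $x+g/\sqrt s$ when $x$ has law $\mu$.

The derivatives of $\log Z$ grow at most polynomially in $g$, locally uniformly in $(x,s)$. Hence $U$ is smooth, and we may differentiate under $\E$ and integrate by parts in $g$. If $x\in\spt\mu$ and $R=\operatorname{diam}\spt\mu$, then $|\log Z|\le\sqrt sR|g|+sR^2/2$. Thus $\mathcal I(s)\to0$ as $s\downarrow0$.

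\begin{lemma}[A dimension-free differential inequality]\label{lem:pointwise}
The matrix $\Der X_s$ is symmetric, and at every point
\[
 2s\,\partial_sU\ge s|X_s|^2+|I-\Der X_s|^2.
\]
\end{lemma}
\begin{proof}
Symmetry holds because $X_s$ is a gradient. Divide the integrand of $Z$ by $Z$ to obtain a probability measure in $y$. Let $m=m(x,s,g)$ be its mean and $C$ its covariance matrix. Differentiation gives
\[
 X_s=\E(x-m),\qquad \Der_xm=sC,\qquad \Der_gm=\sqrt s\,C.
\]
By Gaussian integration by parts,
\begin{equation}\label{eq:stein}
 \E[(m-x)\otimes g]=\sqrt s\,\E C=s^{-1/2}(I-\Der X_s).
\end{equation}
Differentiating in $s$ and using the trace of the first identity in \eqref{eq:stein}, we get
\[
 2\,\partial_sU=\E\bigl[|m-x|^2+\trace C-s^{-1/2}g\cdot(m-x)\bigr]=\E|m-x|^2.
\]
The functions $1,g_1,\ldots,g_N$ are orthonormal, so Bessel's inequality yields
\[
 \E|m-x|^2\ge|\E(m-x)|^2+\bigl|\E[(m-x)\otimes g]\bigr|^2=|X_s|^2+s^{-1}|I-\Der X_s|^2.\qedhere
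\]
\end{proof}

\begin{lemma}[Small scales]\label{lem:small}
Suppose in addition that $\mu=\|V\|$, where $V=\mathbf v(S,\theta)$ is a rectifiable $d$-varifold with $\|\delta V\|(\R^N)<\infty$ and $\cH^d(S)<\infty$. Then
\[
 \limsup_{s\to\infty}\bigl(2\mathcal I(s)-d\log s\bigr)\le2\log\cH^d(S)-d\log(2\pi e).
\]
\end{lemma}
\begin{proof}
Let $h(x)=\sup_{r>0}\|\delta V\|(B_r(x))/\mu(B_r(x))$. The Besicovitch covering theorem gives $\mu\{h>t\}\le C_N\|\delta V\|(\R^N)/t$, so $\log(1+h)\in L^1(\mu)$. By the monotonicity formula \cite[\S40]{Simon}, the function $r\mapsto e^{h(x)r}r^{-d}\mu(B_r(x))$ is nondecreasing whenever $h(x)<\infty$. Evaluating it at the radius $r/(1+h(x))$, we obtain for $\mu$-almost every $x$
\[
 r^{-d}\mu(B_r(x))\ge\vartheta(x):=e^{-1}\omega_d\,\theta(x)(1+h(x))^{-d}\qquad(0<r\le1).
\]
Since $\int\theta^{-1}\dd\mu=\cH^d(S)<\infty$, the negative parts of $\log\theta$ and $\log\vartheta$ are $\mu$-integrable. Restricting the integral defining $Z$ to $B_{1/\sqrt s}(x)$ gives
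\begin{equation}\label{eq:minorant}
 \log(s^{d/2}Z)\ge\log\vartheta(x)-|g|-\tfrac12\qquad(s\ge1).
\end{equation}

At $\mu$-almost every $x$ the blow-ups of $\mu$ converge to $\theta(x)\cH^d\restr T_xS$. Therefore, for every $g$,
\[
 \liminf_{s\to\infty}s^{d/2}Z\ge\theta(x)\int_{T_xS}e^{g\cdot v-|v|^2/2}\dd\cH^d(v)
 =\theta(x)(2\pi)^{d/2}e^{|\Pi_xg|^2/2}.
\]
By \eqref{eq:minorant}, Fatou's lemma applies in $(x,g)$. As $\E|\Pi_xg|^2=d$, it gives
\[
 \liminf_{s\to\infty}\Bigl(\frac d2\log s-\mathcal I(s)\Bigr)\ge\frac d2\log(2\pi e)+\int\log\theta\dd\mu.
\]
Finally, $\int\log\theta\dd\mu\ge-\log\int\theta^{-1}\dd\mu=-\log\cH^d(S)$ by Jensen's inequality.
\end{proof}

\section{Varifolds of Cheeger type}\label{sec:cheeger}

Let $K>0$. We say that a rectifiable $d$-varifold $V$ is \emph{$K$-Cheeger} if $\mu=\|V\|$ is a compactly supported probability measure and
\begin{equation}\label{eq:cheeger}
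 \int w\dd\|\delta V\|\le\int\bigl(Kw+|\nabla^Vw|\bigr)\dd\mu\qquad\bigl(0\le w\in C^1(\R^N)\bigr).
\end{equation}
In particular $\|\delta V\|(\R^N)\le K$. The measure $\|\delta V\|$ may be singular with respect to $\mu$.

Below, $\chi_R$ denotes smooth compactly supported cutoffs with $0\le\chi_R\uparrow1$ and $|\nabla\chi_R|\le2/R$. For any varifold $V$ of finite mass $M$,
\begin{equation}\label{eq:cutoff}
 \|\delta(\chi_RV)\|(\R^N)\le\|\delta V\|(\R^N)+2M/R.
\end{equation}

\begin{lemma}[Reduction]\label{lem:reduction}
Let $V=\mathbf v(S,\theta)$ have finite mass $M$, and suppose that $\|\delta V\|(\R^N)<KM$. Then there is a $K$-Cheeger varifold $\mathbf v(S',\theta')$ with $S'\subset S$.
\end{lemma}
\begin{proof}
By \eqref{eq:cutoff} we may assume that $\mu=\|V\|$ has compact support. For $\varphi\in C^1(\R^N;[0,1])$ put
\[
 \lambda_\varphi=\varphi\|\delta V\|+|\nabla^V\varphi|\,\mu,\qquad
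 \mathcal F(\varphi)=\lambda_\varphi(\R^N)-K\int\varphi\dd\mu.
\]
The product rule gives $\|\delta(\varphi V)\|\le\lambda_\varphi$. Moreover $-KM\le\inf\mathcal F\le\mathcal F(1)<0$. Take a minimizing sequence $\varphi_j$ converging weakly$^*$ in $L^\infty(\mu)$ to a function $\varphi$. Then $K\int\varphi\dd\mu\ge-\inf\mathcal F>0$, and $\varphi_jV\to\varphi V$ as varifolds.

If $w\in C^1(\R^N;[0,1])$, then
\[
 \inf\mathcal F\le\mathcal F((1-w)\varphi_j)
 \le\mathcal F(\varphi_j)-\int w\dd\lambda_{\varphi_j}+\int\bigl(Kw+|\nabla^Vw|\bigr)\varphi_j\dd\mu.
\]
By the lower semicontinuity of the total first variation,
\[
 \int w\dd\|\delta(\varphi V)\|\le\liminf_{j\to\infty}\int w\dd\lambda_{\varphi_j}
 \le\int\bigl(Kw+|\nabla^Vw|\bigr)\varphi\dd\mu.
\]
Homogeneity and compactness of the support extend this to all $0\le w\in C^1(\R^N)$. It remains to divide $\varphi V$ by its mass.
\end{proof}

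\begin{theorem}[Size of a Cheeger varifold]\label{thm:size}
If $V=\mathbf v(S,\theta)$ is $K$-Cheeger, then
\[
 K^d\,\cH^d(S)\ge\Bigl(\frac{2\pi e}{d}\Bigr)^{d/2}(d-1)^{d-1/2}.
\]
\end{theorem}
\begin{proof}
We may assume $\cH^d(S)<\infty$. Apply Section~\ref{sec:entropy} to $\mu=\|V\|$. Put $n=d-1$, and parametrize $s\in(0,\infty)$ by
\[
 s=s(a)=K^2a\,(a+d/n),\qquad a>0.
\]

\noindent\emph{Step 1: two bounds for the first variation.}
Fix $s$ and write $X=X_s$. Let $b_1\ge\cdots\ge b_d\ge0$ be the largest singular values of $\Pi\Der X$, a matrix of rank at most $d$. Set
\[
 t=\delta V(X)=\int\trace(\Pi\Der X)\dd\mu.
\]
Since $|\trace(\Pi\Der X)|\le\sum b_i$ and $\mu$ has unit mass,
\begin{equation}\label{eq:t1}
 t^2\le\int\Bigl(\sum b_i\Bigr)^2\dd\mu.
\end{equation}
The symmetry of $\Der X$ gives $\nabla^V|X|^2=2(\Pi\Der X)X$, which has length at most $2b_1|X|$. By the Cauchy--Schwarz inequality and \eqref{eq:cheeger} with $w=|X|^2$,
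\begin{equation}\label{eq:t2}
 t^2\le K\int|X|^2\dd\|\delta V\|\le\int\bigl(K^2|X|^2+2K|X|b_1\bigr)\dd\mu.
\end{equation}
Thus the gradient term in \eqref{eq:cheeger} costs only one of the $d$ singular values. This is why the final loss does not grow with $d$.

\medskip\noindent\emph{Step 2: the growth of the entropy.}
We have
\[
 |I-\Der X|^2\ge|\Pi-\Pi\Der X|^2=d-2\trace(\Pi\Der X)+\sum b_i^2.
\]
Lemma~\ref{lem:pointwise} therefore gives
\begin{equation}\label{eq:growth}
 2s\,\mathcal I'(s)\ge d-2t+\int\Bigl(s|X|^2+\sum b_i^2\Bigr)\dd\mu.
\end{equation}
Write $\varrho=K|X|$. Completing a square, we find
\[
 s|X|^2-a(\varrho^2+2\varrho b_1)=\frac{a(1+na)}{n}\varrho^2-2a\varrho b_1\ge-\frac{na}{1+na}\,b_1^2.
\]
By the Cauchy--Schwarz inequality it follows that
\[
 s|X|^2+\sum b_i^2-a(\varrho^2+2\varrho b_1)\ge\frac{b_1^2}{1+na}+\sum_{i=2}^db_i^2\ge\frac{(\sum b_i)^2}{d+na}.
\]
Insert this in \eqref{eq:growth}, use \eqref{eq:t1} and \eqref{eq:t2}, and minimize over $t$. Since $1+a(d+na)=(1+a)(1+na)$, the result is
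\begin{equation}\label{eq:ode}
 2s\,\mathcal I'(s)\ge d-2t+\Bigl(a+\frac1{d+na}\Bigr)t^2\ge d-\frac{d+na}{(1+a)(1+na)}.
\end{equation}

\noindent\emph{Step 3: integration.}
Multiply \eqref{eq:ode} by $s'(a)/s(a)=(d+2na)/(a(d+na))$. A decomposition into partial fractions gives
\[
 \frac{\mathrm d}{\mathrm da}\,2\mathcal I(s(a))\ge\frac{dn}{d+na}+\frac1{1+a}+\frac{n^2}{1+na}.
\]
As $\mathcal I(s)\to0$ for $s\downarrow0$,
\[
 2\mathcal I(s(a))\ge d\log(1+na/d)+\log(1+a)+n\log(1+na).
\]
Since $s(a)/a^2\to K^2$ as $a\to\infty$, we conclude that
\[
 \liminf_{s\to\infty}\bigl(2\mathcal I(s)-d\log s\bigr)\ge(2d-1)\log n-d\log d-2d\log K.
\]
Comparison with Lemma~\ref{lem:small} proves the theorem.
\end{proof}

\section{The isoperimetric inequality}\label{sec:iso}

Define
\begin{equation}\label{eq:kappa}
 \kappa_d=\frac{(2\pi e/d)^{d/2}(d-1)^{d-1/2}}{d^d\omega_d},\qquad
 \beta_d=\frac{\Gamma(\frac{d+4}2)}{\Gamma(\frac{d+5}2)}\prod_{j=5}^{d+4}\frac{\Gamma(\frac j2+\frac1{2d})}{\Gamma(\frac j2)},
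\end{equation}
and
\begin{equation}\label{eq:K}
 \Kiso=
 \begin{cases}
 d\,\omega_d^{1/d},&q\le4,\\[1mm]
 d\max\bigl\{(\omega_{N-4}/\omega_{q-4})^{1/d},\ \beta_d\,\omega_d^{1/d}\bigr\},&q\ge5.
 \end{cases}
\end{equation}

In this section $V$ is a $d$-varifold in $\R^N$ with $\mu=\|V\|$,
\[
 0<M:=\mu(\R^N)<\infty,\qquad \|\delta V\|(\R^N)<\infty.
\]
If $\delta V=-H\mu+\eta\sigma$ is the Lebesgue decomposition, with $|\eta|=1$, then $\|\delta V\|(\R^N)=\sigma(\R^N)+\int|H|\dd\mu$. By Allard's rectifiability theorem \cite[5.5(1)]{Allard}, the restriction of $V$ to the set where $\mu$ has positive upper $d$-density is a rectifiable varifold $\mathbf v(S,\theta)$. We call it the rectifiable part of $V$.

\begin{theorem}[Arbitrary codimension]\label{thm:universal}
One has $\kappa_d>\sqrt\pi/e$ for every $d\ge2$. If $V=\mathbf v(S,\theta)$ is rectifiable and $\cH^d(S)<\infty$, then
\begin{equation}\label{eq:universal}
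 \|\delta V\|(\R^N)^d\ge\kappa_d\,d^d\omega_d\,\frac{M^d}{\cH^d(S)}.
\end{equation}
In particular, \eqref{eq:intro-1} holds if $V$ is rectifiable and $\theta\ge\theta_0>0$.
\end{theorem}

\begin{theorem}[Arbitrary varifolds]\label{thm:sobolev}
If $\mathbf v(S,\theta)$ is the rectifiable part of $V$, then
\begin{equation}\label{eq:sobolev}
 \|\delta V\|(\R^N)\ge\Kiso\Bigl(\int_S\theta^p\dd\cH^d\Bigr)^{1/p}\ge\Kiso\,M^{-1/d}\int_S\theta^{1/d}\dd\mu.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $K>\|\delta V\|(\R^N)/M$. Lemma~\ref{lem:reduction} and Theorem~\ref{thm:size} give $K^d\cH^d(S)\ge\kappa_dd^d\omega_d$, which proves \eqref{eq:universal}. If $\theta\ge\theta_0$, then $\cH^d(S)\le M/\theta_0$.

It remains to estimate $\kappa_d$. Stirling's bound $\Gamma(x+1)>\sqrt{2\pi x}\,(x/e)^xe^{1/(12x+1)}$ holds for $x\ge1$. At $x=d/2$ it yields
\[
 \kappa_d>\sqrt\pi\,(1-1/d)^{d-1/2}\,e^{1/(6d+1)}.
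\]
The right side is at least $\sqrt\pi/e$, because
\[
 \Bigl(d-\frac12\Bigr)\log\frac d{d-1}=\sum_{k\ge0}\frac{(2d-1)^{-2k}}{2k+1}
 \le1+\frac1{12d(d-1)}\le1+\frac1{6d+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
The second inequality is H\"older's, since $\int_S\theta^p\dd\cH^d=\int_S\theta^{1/(d-1)}\dd\mu$. For the first, \eqref{eq:cutoff} and monotone convergence allow us to assume that $\mu$ has compact support.

Identify planes with their orthogonal projections, and let $A(x)$ be the mean of the planes of $V$ at $x$. Then $\bA=A\mu$ satisfies
\[
 \delta V(X)=\int A\bullet\Der X\dd\mu,\qquad \|\Div\bA\|=\|\delta V\|(\R^N),\qquad \bA\ge\theta\,\Pi\,\cH^d\restr S.
\]

\noindent\emph{Step 1: the direct estimate.}
If $q\ge4$, apply Theorem~\ref{thm:matrix} with $\Xi=\theta\Pi$. Since $\G(\Xi)=\theta$, it gives the constant $d(\omega_{N-4}/\omega_{q-4})^{1/d}$, which equals $d\omega_d^{1/d}$ for $q=4$. If $q<4$, regard $V$ as a varifold in $\R^{d+4}$; this does not change its total first variation.

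\medskip\noindent\emph{Step 2: linear images.}
Let $L:\R^N\to\R^{d+4}$ be linear, and put $\bA_L=L_\#(LAL^T\mu)$. Write $\delta V=\nu\|\delta V\|$ with $|\nu|=1$. Testing $\delta V$ with fields of the form $L^T(X\circ L)$ shows that
\[
 \|\Div\bA_L\|\le\int|L\nu|\dd\|\delta V\|.
\]
Let $J_L(x)$ be the Jacobian of $L|_{T_xS}$, and let $S_L=S\cap\{J_L>0\}$. After discarding a null set, we may take $S_L$ to be $\sigma$-compact. By the area formula,
\[
 \bA_L\ge\Xi\,\cH^d\restr L(S_L),\qquad
 \Xi(y)=\sum_{x\in S_L,\ Lx=y}\frac{\theta(x)}{J_L(x)}\,L\Pi_xL^T.
\]
For almost every $y$, the range of each summand is the tangent plane of $L(S_L)$ at $y$. On this plane $L\Pi_xL^T$ has determinant $J_L(x)^2$. Minkowski's determinant inequality therefore gives
\[
 \G(\Xi(y))^p\ge\Bigl(\sum\theta J_L^{2/d-1}\Bigr)^p\ge\sum\theta^pJ_L^{(2-d)/(d-1)}.
\]
By Theorem~\ref{thm:matrix} in $\R^{d+4}$ and the area formula once more,
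\begin{equation}\label{eq:linear}
 \int|L\nu|\dd\|\delta V\|\ge d\omega_d^{1/d}\,\bigl\|\theta J_L^{1/d}\bigr\|_{L^p(\cH^d\restr S)}.
\end{equation}

\noindent\emph{Step 3: averaging.}
Let $L$ have independent standard Gaussian entries. Let $r_j$ be the lengths of independent standard Gaussian vectors in $\R^j$, so that
\[
 \E\,r_j^\alpha=2^{\alpha/2}\,\Gamma\bigl(\tfrac{j+\alpha}2\bigr)\big/\Gamma\bigl(\tfrac j2\bigr).
\]
For fixed $x$, the variable $|L\nu(x)|$ has the law of $r_{d+4}$. By Gram--Schmidt orthogonalization, $J_L(x)$ has the law of $r_5\cdots r_{d+4}$. Hence $\E J_L^{1/d}$ and $\E|L\nu|$ do not depend on $x$, and their ratio is $\beta_d$. Take expectations in \eqref{eq:linear} and use the convexity of the $L^p$ norm. This gives the constant $\beta_d\,d\omega_d^{1/d}$.
\end{proof}

\begin{corollary}[Sharpness in codimension at most four]\label{cor:sharp}
If $q\le4$, the constant $\Kiso=d\omega_d^{1/d}$ in \eqref{eq:sobolev} is optimal. For every $q\ge3$, $\Kiso$ is strictly larger than the constant $d(N\omega_N/(q\omega_q))^{1/d}$ of \cite{Brendle,Santilli,Tsiamis}.
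\end{corollary}
\begin{proof}
Let $q\le4$. For a flat $d$-ball of radius $r$ and constant density $\theta_0$, all three members of \eqref{eq:sobolev} equal $\theta_0d\omega_dr^{d-1}$. For the second assertion, note that $N\omega_N/(q\omega_q)=\omega_{N-2}/\omega_{q-2}$, and that
\[
 \frac{\omega_{d+j}}{\omega_j}=\int_{\{z\in\R^d:|z|<1\}}(1-|z|^2)^{j/2}\dd z
\]
is strictly decreasing in $j\ge0$.
\end{proof}

\begin{corollary}[Integral varifolds and minimal submanifolds]\label{cor:integral}
If $V$ is integral, then $\|\delta V\|(\R^N)^d\ge c\,d^d\omega_dM^{d-1}$, where one may take
\[
 c=1\ \text{ if }q\le4,\qquad c=\frac{441}{512}\ \text{ if }d=2,\qquad c=\frac{\sqrt\pi}{e}\ \text{ in all cases}.
\]
With the same $c$, every compact immersed $d$-dimensional submanifold $\Sigma$ of $\R^N$ satisfies
\[
 \Bigl(|\partial\Sigma|+\int_\Sigma|H|\Bigr)^d\ge c\,d^d\omega_d\,|\Sigma|^{d-1}.
\]
\end{corollary}
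\begin{proof}
Since $\theta\ge1$, we have $\cH^d(S)\le M\le\int_S\theta^p\dd\cH^d$. Apply Theorems~\ref{thm:universal} and~\ref{thm:sobolev}. For $d=2$, the duplication formula gives
\[
 \beta_2=\frac{\Gamma(11/4)\,\Gamma(13/4)}{\Gamma(5/2)\,\Gamma(7/2)}=\frac{21}{16\sqrt2},
\]
so $\beta_2^2=441/512$. The varifold of $\Sigma$ is integral, has mass $|\Sigma|$, and has total first variation at most $|\partial\Sigma|+\int_\Sigma|H|$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Allard} W.~K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972), 417--491.
\bibitem{Almgren} F.~Almgren, Optimal isoperimetric inequalities, \emph{Indiana Univ. Math. J.} 35 (1986), 451--547.
\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{Brendle} S.~Brendle, The isoperimetric inequality for a minimal submanifold in Euclidean space, \emph{J. Amer. Math. Soc.} 34 (2021), 595--603.
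\bibitem{BrendleLog} S.~Brendle, The logarithmic Sobolev inequality for a submanifold in Euclidean space, \emph{Comm. Pure Appl. Math.} 75 (2022), 449--454.
\bibitem{BE} S.~Brendle, M.~Eichmair, Proof of the Michael--Simon--Sobolev inequality using optimal transport, \emph{J. Reine Angew. Math.} 804 (2023), 1--10.
\bibitem{Cabre} X.~Cabr\'e, Elliptic PDE's in probability and geometry: symmetry and regularity of solutions, \emph{Discrete Contin. Dyn. Syst.} 20 (2008), 425--457.
\bibitem{CM} J.~S. Case, D.~Mengesha, The sharp $L^2$-Michael--Simon inequality, arXiv:2610.12309.
\bibitem{Castillon} P.~Castillon, Submanifolds, isoperimetric inequalities and optimal transportation, \emph{J. Funct. Anal.} 259 (2010), 79--103.
\bibitem{DGPR} G.~De Philippis, L.~Gennaioli, A.~Pigati, F.~Rindler, Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality, arXiv:2609.34573.
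\bibitem{Federer} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{Gaudet} M.~Gaudet, Alexandrov's theorem for integral varifolds and applications to geometric inequalities, arXiv:2609.20628.
\bibitem{GSV} D.~Guo, S.~Shamai, S.~Verd\'u, Mutual information and minimum mean-square error in Gaussian channels, \emph{IEEE Trans. Inform. Theory} 51 (2005), 1261--1282.
\bibitem{HX} B.-X. Han, Z.-F. Xu, Optimal transport and the ABP method in higher codimension, arXiv:2608.27248.
\bibitem{MS} J.~H. Michael, L.~M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, \emph{Comm. Pure Appl. Math.} 26 (1973), 361--379.
\bibitem{Santilli} M.~Santilli, The optimal isoperimetric inequality for varifolds, arXiv:2609.24716.
\bibitem{Serre} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.
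\bibitem{Simon} L.~Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.
\bibitem{Stam} A.~J. Stam, Some inequalities satisfied by the quantities of information of Fisher and Shannon, \emph{Information and Control} 2 (1959), 101--112.
\bibitem{Stone} A.~Stone, On the isoperimetric inequality on a minimal surface, \emph{Calc. Var. Partial Differential Equations} 17 (2003), 369--391.
\bibitem{Sun} Sun, A note on isoperimetric inequality for a minimal submanifold in Euclidean space, \emph{Differential Geom. Appl.}; cited after \cite{XZ}.
\bibitem{Tsiamis} R.~Tsiamis, The sharp isoperimetric inequality for varifolds in codimension two, arXiv:2609.22447.
\bibitem{Villani} C.~Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.
\bibitem{XZ} Z.-F. Xu, Z.-N. Zhu, Sharp Sobolev inequalities on minimal immersions via optimal transport, arXiv:2610.13052.
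\end{thebibliography}

\end{document}
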